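# Lévy concentration from O(n log n) plane rotations: fast Gordon, Dvoretzky and Kashin theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a random orthogonal $n\times n$ matrix $U$ that is a product of $O(n\log n)$ plane rotations and reflections. For every unit vector $x$, the vector $Ux$ can be coupled with a uniform point $\theta$ of the sphere so that $\mathbb P(|Ux-\theta|>t)\le 2e^{-cnt^2}$ for all $t>0$. The number of factors is optimal up to a constant. As consequences we obtain, with $O(n\log n)$ multiplication time:

- Gordon's theorem for arbitrary sets, with the Gaussian target dimension;
- restricted isometries with the optimal number of rows at every sparsity;
- the Dvoretzky–Milman theorem for arbitrary norms;
- Kashin splittings with constant distortion.

## 1. Introduction

Many optimal embeddings come from applying a Haar-random rotation and using concentration of measure on the sphere. The resulting matrices are dense and unstructured. We ask whether the same guarantees can be had at the cost of a fast Fourier transform, with no logarithmic loss and no restriction on the parameters.

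### Previous results

**Arbitrary sets.** Let $T\subset S^{n-1}$ have Gaussian width $w(T)=\mathbb E\sup_{x\in T}\langle g,x\rangle$. Gordon [Gor] showed that a Gaussian matrix with $O(\varepsilon^{-2}(w(T)^2+1))$ rows preserves norms on $T$ up to $1\pm\varepsilon$. Oymak, Recht and Soltanolkotabi [ORS] gave a fast version that loses a factor $\log^4 n$. Sun and Xu [SX] recently reduced the loss to $\log^4(e+w(T)/\varepsilon)$, and ask whether Hadamard-based embeddings can attain the Gaussian bound.

**Restricted isometries.** When $T$ is the set of $s$-sparse unit vectors, the optimal number of rows is of order $\varepsilon^{-2}s\log(en/s)$. With multiplication time $O(n\log n)$, this was known only for $s$ up to about $\sqrt n$ [AL09, AR, JPSSS]; see also [Chi]. For larger $s$, the known bounds lose logarithmic factors [RV, NPW]. At fixed distortion the best is $O(s\log(2s)\log(2en/s))$, due to Burstein, Iosevich and Krause [BIK]. For randomly subsampled Hadamard matrices the extra logarithm is necessary [BLLMR].

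**Euclidean sections.** The space $\ell_1^n$ has subspaces of proportional dimension and constant Euclidean distortion [Mil, Kas]. Spans of $n/2$ Walsh functions have fast multiplication and achieve distortion $O(\sqrt{\log n}\,(\log\log n)^{5/2})$ [GMPT]. Indyk's explicit embedding [Ind] has distortion $1+o(1)$ but loses a factor $2^{O((\log\log n)^2)}$ in the dimension. The embeddings of Indyk and Szarek [IS] are tensor powers, so they can be applied in time $n^{1+\gamma}$, but their constants deteriorate as $\gamma\to0$. We know of no earlier construction with proportional dimension, constant distortion and time $n\log^{O(1)}n$.

**Approximating the uniform measure.** Kac's walk mixes on the sphere in $O(n\log n)$ steps [PS]. After that many steps, however, it has left $e_1$ untouched with probability $n^{-O(1)}$. The concentration proofs of the results above need failure probabilities as small as $e^{-cn}$.

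### New results

Throughout, $C,c>0$ denote absolute constants, $|\cdot|$ is the Euclidean norm, $\mu$ is the uniform probability measure on $S^{n-1}$, and $\theta\sim\mu$. A *gate* is an orthogonal matrix that acts on at most two coordinates. Applying a gate takes $O(1)$ arithmetic operations.

**Theorem 1.** For every $n\ge2$ there is a random orthogonal $n\times n$ matrix $U$, always a product of at most $Cn\log n$ gates, with the following properties.

(a) For every $x\in S^{n-1}$ there is a coupling of $Ux$ and $\theta$ with
$$\mathbb E\exp\big(cn|Ux-\theta|^2\big)\le2 .$$
In particular, for every 1-Lipschitz $f:S^{n-1}\to\mathbb R$ and every $t>0$,
$$\mathbb P\big(|f(Ux)-\mathbb Ef(\theta)|>t\big)\le4e^{-cnt^2}. \tag{1}$$

(b) Let $U^{(j)}$ be a product of $j$ independent copies of $U$. For every $x\in S^{n-1}$, every Borel set $\mathcal A\subset S^{n-1}$ and every $t>0$,
$$\mathbb P(U^{(j)}x\in\mathcal A)\le\mu\{y:\operatorname{dist}(y,\mathcal A)\le t\}+\big(2e^{-cnt^2}\big)^j .$$

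Section 8 shows that (a) requires $\Omega(n\log n)$ gates. The theorem settles the three embedding problems above.

**Corollary 2 (fast Gordon theorem).** Let $\Phi$ consist of the first $m\le n$ rows of $\sqrt{n/m}\,U$. Let $T\subset S^{n-1}$ and $\varepsilon,\delta\in(0,1/2)$. If
$$m\ge C\varepsilon^{-2}\big(w(T)^2+\log(2/\delta)\big),$$
then $\sup_{x\in T}\big||\Phi x|-1\big|\le\varepsilon$ with probability at least $1-\delta$.

The $s$-sparse unit vectors have $w(T)^2\le Cs\log(en/s)$. So for **every** $s$ and $\varepsilon$ there are restricted isometries with $O(\varepsilon^{-2}s\log(en/s))$ rows such that both $\Phi$ and $\Phi^{\mathsf T}$ can be applied in time $O(n\log n)$. If this row count exceeds $n$, use the identity. As a by-product, a set of $N$ points has $w(T)^2\le2\log N$. This gives a Johnson–Lindenstrauss transform with $O(\varepsilon^{-2}\log N)$ rows and time $O(n\log n)$ for all $N$ and $\varepsilon$.

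**Corollary 3 (fast Dvoretzky–Milman theorem).** Let $\|\cdot\|_*$ be any norm on $\mathbb R^n$ with $\|x\|_*\le b|x|$. Put $M=\mathbb E\|\theta\|_*$ and $k_*=n(M/b)^2$. Let $\varepsilon\in(0,1/2)$, and let $E$ be a subspace of dimension at most $c\varepsilon^2k_*/\log(1/\varepsilon)$. With probability at least $1-4e^{-c\varepsilon^2k_*}$,
$$(1-\varepsilon)M|x|\le\|Ux\|_*\le(1+\varepsilon)M|x|\qquad\text{for all }x\in E.$$
In particular, for fixed $\varepsilon$, the space $\ell_2^k$ embeds into $\ell_1^{O(k)}$ with distortion $1+\varepsilon$ in time $O(k\log k)$.

**Corollary 4 (fast Kashin theorem).** For every $\alpha\in(0,1)$ there are $j=j(\alpha)$ and $c_\alpha>0$ with the following property. For every subspace $E$ of dimension at most $(1-\alpha)n$, with probability at least $1-e^{-n}$,
$$c_\alpha\sqrt n\,|x|\le\|U^{(j)}x\|_1\le\sqrt n\,|x|\qquad\text{for all }x\in E.$$
In particular, for even $n$, some product of $O(n\log n)$ gates maps the two coordinate halves of $\mathbb R^n$ onto orthogonal subspaces of $\ell_1^n$ with bounded distortion.

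**Sampling.** The law of $U$ depends on two auxiliary matrices $G$ and $V$, which are drawn once. They have the required properties with probability at least $1-n^{-10}$, and all statements above are conditional on this event. In the real-arithmetic model, all gates can be sampled in expected time $n\log^{O(1)}n$. The constants are very large, and we do not optimize them.

### Method

The starting point is the argument of Ailon and Liberty [AL10] for finite point sets. They split a vector into a sparse head and a flat tail. Random signs control the tail, and a uniform estimate of Rudelson and Vershynin controls the head.

We repeat this splitting along a product of matrices, so that the bounds on the heads multiply (Section 3). The Rudelson–Vershynin estimate is vacuous for heads of density above $1/\log^4n$. For those we build an expander circuit that forces any surviving head through a much sparser state (Section 4). Together these give a subgaussian orthogonal matrix (Section 5). Finally, we show that Kac's walk, started from a subgaussian vector, approaches the uniform measure with Gaussian tails (Section 6). Ailon and Chazelle [AC] first proposed Kac's walk for dimension reduction.

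## 2. Notation and standard tools

The letter $D$, with any decoration, denotes a diagonal matrix of independent uniform signs. Distinct such matrices are independent of each other and of everything constructed before them.

When $n$ is a power of two, $H$ is the normalized Walsh–Hadamard matrix, which is a product of $\frac12n\log_2n$ gates. A sign matrix is a product of at most $n$ gates. An orthogonal $B\times B$ matrix is a product of at most $B^2$ gates.

We use the following facts. In them, $\epsilon$ is a uniform sign vector.

**(F1) Khintchine and Hoeffding.** For $p\ge1$, $\|\langle\epsilon,a\rangle\|_{L^p}\le\sqrt p\,|a|$. Also $\mathbb P(|\langle\epsilon,a\rangle|>t|a|)\le2e^{-t^2/2}$.

**(F2) Talagrand [Ta95].** If $f$ is convex and $b$-Lipschitz on $\mathbb R^n$, then $\mathbb P(|f(\epsilon)-\operatorname{med}f(\epsilon)|>t)\le4e^{-t^2/(16b^2)}$.

**(F3) Lévy.** If $f$ is 1-Lipschitz on $S^{n-1}$, then $\mathbb P(|f(\theta)-\mathbb Ef(\theta)|>t)\le2e^{-cnt^2}$. Also $\mathbb P(|\theta_1|>t)\le2e^{-nt^2/2}$.

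**(F4) Rudelson–Vershynin [RV, Lemma 3.5].** Let $x_1,\dots,x_n\in[-1,1]^n$, and let $x_i^S$ be the restriction of $x_i$ to $S$. For $2\le r\le n$,
$$\mathbb E\max_{|S|\le r}\Big\|\sum_i\epsilon_i\,x_i^S\otimes x_i^S\Big\|\le C\sqrt r\,\log^2n\;\max_{|S|\le r}\Big\|\sum_ix_i^S\otimes x_i^S\Big\|^{1/2}.$$

**(F5) Margulis and Gabber–Galil; see [HLW, Theorem 8.2].** For every $q$ there is an explicit 8-regular multigraph on $q^2$ vertices whose nontrivial eigenvalues have absolute value at most $5\sqrt2$.

For real $r>0$, let $\Sigma_r$ be the set of vectors of norm at most one with at most $r$ nonzero coordinates. For $1\le r\le n$ put
$$\ell(r)=r\log(5en/r).$$
Taking a $\frac12$-net of the unit ball on each support gives a set $\mathcal N_r\subset\Sigma_r$ with
$$|\mathcal N_r|\le e^{\ell(r)},\qquad\Sigma_r\subset2\operatorname{conv}\mathcal N_r. \tag{2}$$

For a fixed orthogonal $n\times n$ matrix $W$ and a random orthogonal matrix $Q$, define
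$$u_W(\sigma)=\max_{x,y\in\Sigma_{\sigma n}}\langle Wx,y\rangle,\qquad\kappa_p(Q)=\sup_{|x|,|y|\le1}\|\langle Qx,y\rangle\|_{L^p}.$$
Both quantities are at most one. A small value of $u_W(\sigma)$ is an uncertainty principle at density $\sigma$.

Until the last step of Section 5, **$n$ is a sufficiently large power of 4**.

## 3. Two head–tail lemmas

**Lemma 5.** Let $W_1,\dots,W_L$ be fixed orthogonal matrices, and let $Q=D_LW_LD_{L-1}\cdots D_1W_1D_0$. For $p\ge1$ and $0<\sigma\le1$,
$$\kappa_p(Q)\le(L+1)\sqrt{\frac p{\sigma n}}+\prod_{t=1}^Lu_{W_t}(\sigma).$$

*Proof.* Fix $|x|,|y|\le1$ and put $z_0=x$. Write $z_t=h_t+\tau_t$, where $h_t$ keeps the coordinates of absolute value greater than $(\sigma n)^{-1/2}$. Put $z_{t+1}=W_{t+1}D_th_t$. All these vectors have norm at most one, so $h_t\in\Sigma_{\sigma n}$. Hence $|h_t|\le u_{W_t}(\sigma)|h_{t-1}|$.

Let $Q_{>t}=D_LW_L\cdots D_{t+1}W_{t+1}$, with $Q_{>L}=I$. Then
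$$Qx=D_Lh_L+\sum_{t=0}^LQ_{>t}D_t\tau_t .$$
The pair $(\tau_t,Q_{>t})$ is independent of $D_t$, and $\|\tau_t\|_\infty\le(\sigma n)^{-1/2}$. By (F1), $\|\langle D_t\tau_t,Q_{>t}^{\mathsf T}y\rangle\|_{L^p}\le\sqrt{p/(\sigma n)}$. Sum over $t$. ∎

As in [AL09], we measure flatness by the $\ell_4$ norm. Put
$$K=\{z\in\mathbb R^n:\|z\|_4\le2n^{-1/4}\}.$$

**Lemma 6.** Let $Q$ be a random orthogonal matrix independent of $D$. For $|x|\le1$ and $1\le p\le n$,
$$\|\operatorname{dist}(HDQx,K)\|_{L^p}\le C\kappa_{\ell(p)}(Q).$$

*Proof.* Condition on $Q$. Write $Qx=h+\tau$, where $h$ keeps the $\lfloor p\rfloor$ coordinates of largest absolute value. Then $\|\tau\|_\infty\le|h|\sqrt{2/p}$.

Each coordinate of $HD\tau$ is a Rademacher sum of variance at most $1/n$. So $\mathbb E\|HD\tau\|_4^4\le3/n$, and $\mathbb P(HD\tau\notin K)\le3/16$. As a function of the signs, $\operatorname{dist}(HD\tau,K)$ therefore has median zero. It is also convex and $\|\tau\|_\infty$-Lipschitz. By (F2), its $L^p$ norm is at most $C\sqrt p\,\|\tau\|_\infty\le C|h|$. Since $|HDh|=|h|$, the conditional $L^p$ norm of $\operatorname{dist}(HDQx,K)$ is at most $C|h|$.

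By (2), $|h|\le2\max_{y\in\mathcal N_p}|\langle Qx,y\rangle|$. Since $\ell(p)\ge p$,
$$\big\||h|\big\|_{L^p}\le2|\mathcal N_p|^{1/\ell(p)}\kappa_{\ell(p)}(Q)\le2e\,\kappa_{\ell(p)}(Q).\qquad∎$$

## 4. An uncertainty principle at every density

### 4.1 Small densities

**Lemma 7.** With probability at least $1-n^{-20}$, the matrix $G=HDH$ satisfies
$$u_G(\sigma)\le C\sqrt\sigma\,\log^2n\qquad\text{for all }0<\sigma\le1. \tag{3}$$

*Proof.* For $2\le r\le n$, let $\phi_r$ be the largest norm of a principal submatrix of $G$ of order at most $r$. Applying (F4) to the rows of $\sqrt nH$ gives $\mathbb E\phi_r\le C\sqrt{r/n}\,\log^2n$.

The quantity $\phi_r$ is a maximum of linear forms $\sum_i\epsilon_i(Hx)_i(Hy)_i$ with $x,y\in\Sigma_r$. Since $\|Hx\|_\infty\le\sqrt{r/n}$, it is convex and $\sqrt{r/n}$-Lipschitz in the signs. By (F2), with probability at least $1-4ne^{-(\log n)^4/16}$, we have $\phi_r\le C\sqrt{r/n}\,\log^2n$ for all $r$.

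If $\sigma n<1$, then $u_G(\sigma)=0$. Otherwise $u_G(\sigma)\le\phi_r$ for $r=\min(n,2\lfloor\sigma n\rfloor)$. ∎

Fix such a $G$.

### 4.2 A circuit with a bottleneck

Let $B=64^j$ be the largest power of 64 not exceeding $\frac14\log_2n$, and put
$$\lambda=(\log n)^{-1/20}.$$

**The inner matrix.** Fix an orthogonal $B\times B$ matrix $A$ with
$$u_A(\eta)\le C\eta^{1/3}\qquad\text{for all }0<\eta\le1. \tag{4}$$
A Haar-random matrix has this property with probability at least $1/2$. To see this, use (2) and (F3) in dimension $B$. They give $u_A(r/B)\le4\sqrt{6(r/B)\log(5eB/r)}$ for all integers $1\le r\le B$, except with probability at most $\sum_r2(5e)^{-r}<1/2$. The property can be checked by examining at most $4^B\le\sqrt n$ submatrices.

**The graph.** The number $n/B$ is a square. Take the graph of (F5) on $n/B$ vertices, raise it to the power $2j$, and pass to the bipartite double cover. The result is a $B$-regular bipartite multigraph with $n$ edges. On vectors of mean zero, its normalized biadjacency matrix $\mathsf P$ has norm at most $(50/64)^j\le B^{-1/17}\le\lambda$.

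The *density* of a set of vertices on one side is its size divided by $n/B$. If $Y$ has density $\alpha$, then $|\mathsf P1_Y-\alpha\mathbf 1|^2\le\lambda^2\alpha n/B$. This gives the following property.

> **(S)** If $Y$ has density $\alpha\le\eta/2$, then the vertices on the other side with more than $\eta B$ edges into $Y$ have density at most $4\lambda^2\alpha/\eta^2$.

**The circuit.** Identify the coordinates of $\mathbb R^n$ with the edges, and label the two sides 0 and 1. Let $Z_t$ be the orthogonal matrix that applies $A$ to the $B$ edges at each vertex on side $t\bmod2$. It is a product of at most $nB$ gates. Put $k=441$ and $L=2k$.

The next proof adapts Zémor's analysis of expander codes [Zem]. Expanders were used to spread Euclidean mass in [Ind, GLR].

**Lemma 8.** Let $\lambda\le\rho\le1$, and let $S_0,\dots,S_L$ be sets of at most $\rho n$ coordinates each. There is a set $S^*$ with $|S^*|\le n/\log^{22}n$ such that
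$$\|M_LZ_LM_{L-1}\cdots M_1Z_1M_0\|\le C\rho^{1/6}$$
whenever each $M_t$ is a diagonal contraction supported on $S_t$ and $M_k$ vanishes on $S^*$.

*Proof.* Put $\eta=3\sqrt\rho$. We may assume $\eta<1$, since otherwise the bound is trivial. Write $E(X)$ for the set of edges incident to a vertex set $X$.

Start with $S_t^0=S_t$. For $i=1,\dots,k$ and $1\le t\le L$, let $X_t^i$ be the set of vertices on side $t\bmod2$ with more than $\eta B$ edges in $S_{t-1}^{i-1}\cup S_t^{i-1}$. For $0\le t\le L$ put
$$S_t^i=S_t^{i-1}\cap E(X_t^i)\cap E(X_{t+1}^i),$$
omitting the undefined term when $t=0$ or $t=L$.

We claim that $X_t^i$ has density at most $\lambda^{i-1}\eta/4$ whenever $i\le t\le L+1-i$. For $i=1$, counting edges gives density at most $2\rho/\eta\le\eta/4$. For the inductive step, let $i+1\le t\le L-i$. Then
$$S_{t-1}^i\cup S_t^i\subset E(Y),\qquad Y=X_{t-1}^i\cup X_{t+1}^i .$$
The set $Y$ lies on the side opposite to $t\bmod2$ and has density at most $\lambda^{i-1}\eta/2$. By (S), the density of $X_t^{i+1}$ is at most $(8\lambda^2/\eta^2)\lambda^{i-1}\eta/4$. Since $\eta^2\ge9\lambda$, the claim follows.

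Set $S^*=E(X_k^k)$. Then $|S^*|\le\lambda^{440}n=n/\log^{22}n$.

Now go through the pairs $(i,t)$ in lexicographic order. At the pair $(i,t)$, multiply both $M_{t-1}$ and $M_t$ by the coordinate projection $P$ onto $E(X_t^i)$. At the start of round $i$, each $M_t$ is then supported on $S_t^{i-1}$.

Since $P$ commutes with $Z_t$, this operation changes the factor $M_tZ_tM_{t-1}$ by $M_t(I-P)Z_tM_{t-1}$. That matrix is block diagonal, with blocks at the vertices outside $X_t^i$. At such a vertex, $M_{t-1}$ and $M_t$ each have at most $\eta B$ nonzero entries. So the operation changes the whole product by at most $u_A(\eta)$ in norm.

After all $kL$ operations, $M_k$ is supported on $S^*$, and so it is zero. The original product therefore has norm at most $kL\,u_A(\eta)\le C\rho^{1/6}$, by (4). ∎

### 4.3 Large densities

Define
$$Z=D_LZ_LD_{L-1}\cdots D_1Z_1D_0,\qquad F=HD\,(D''GD'),\qquad V=FZ.$$
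The matrix $V$ is a product of $O(n\log n)$ gates.

**Proposition 9.** With probability at least $1-n^{-20}$,
$$u_V(\sigma)\le C\max(\sigma,\lambda)^{1/12}\qquad\text{for all }0<\sigma\le1. \tag{5}$$

*Proof.* By monotonicity, it suffices to treat $\sigma=r/n$ for integers $r$ with $\lambda n\le r\le n$. Put $s=n/\log^{20}n$ and $Z_{>t}=D_LZ_L\cdots D_{t+1}Z_{t+1}$.

*Step 1: $F$ flattens every vector that is $s$-sparse at layer $k$.* Let $p=\ell(s)$. For large $n$ we have $p\le\ell(p)\le n/\log^{18}n$. Lemma 5 at density $\log^{-10}n$, together with (3), gives
$$\kappa_{\ell(p)}(D''GD')\le C\log^{-3}n .$$
By Lemma 6 and Markov's inequality, each fixed $z$ with $|z|\le1$ satisfies $\operatorname{dist}(Fz,K)\le C\log^{-3}n$, except with probability $e^{-2p}$.

The matrix $F$ is independent of $D_0,\dots,D_L$. So we can take a union bound over the vectors $z=Z_{>k}D_k\omega$ with $\omega\in\mathcal N_s$. For $a\in K$ and $y\in\Sigma_r$, Hölder's inequality gives $|\langle a,y\rangle|\le2(r/n)^{1/4}$. By (2), except with probability $e^{-p}$,
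$$|\langle FZ_{>k}D_k\omega,y\rangle|\le4(r/n)^{1/4}+C\log^{-3}n\qquad\text{for all }r,\ \omega\in\Sigma_s,\ y\in\Sigma_r. \tag{6}$$

*Step 2: decomposition.* Fix $r$ and $x,y\in\mathcal N_r$, and put $\rho=\sqrt\sigma\ge\lambda$. Run the recursion in the proof of Lemma 5 for $Z$, with threshold $(\rho n)^{-1/2}$ and with one change. At time $k$, write
$$z_k=\omega+h_k+\tau_k .$$
Here $\omega$ keeps the coordinates of absolute value greater than $s^{-1/2}$, and $h_k$ keeps those of absolute value in $((\rho n)^{-1/2},s^{-1/2}]$. Continue the recursion with $h_k$ only. Then $\omega\in\Sigma_s$ and
$$Zx=D_Lh_L+Z_{>k}D_k\omega+\sum_{t=0}^LZ_{>t}D_t\tau_t. \tag{7}$$

*Step 3: the last head is small.* Let $S_t=\operatorname{supp}h_t$, so that $|S_t|\le\rho n$. Let $M_t=D_tP_{S_t}$, where $P_S$ is the coordinate projection onto $S$. Then
$$D_Lh_L=M_LZ_LM_{L-1}\cdots Z_1M_0x .$$
Lemma 8 is deterministic, so it applies to these random sets. Take the set $S^*$ that it provides, and split $M_k=M_k(I-P_{S^*})+M_kP_{S^*}$. This gives
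$$|h_L|\le C\rho^{1/6}+|P_{S^*}h_k|\le C\sigma^{1/12}+\sqrt{|S^*|/s}\le C\sigma^{1/12}+\frac1{\log n}. \tag{8}$$

*Step 4: the tails.* The triple $(\tau_t,Z_{>t},F)$ is independent of $D_t$, and $\|\tau_t\|_\infty\le(\rho n)^{-1/2}$. By (F1), except with probability $2e^{-3\ell(r)}$,
$$|\langle FZ_{>t}D_t\tau_t,y\rangle|\le\sqrt{\frac{6\ell(r)}{\rho n}}=\sigma^{1/4}\sqrt{6\log(5e/\sigma)}\le C\sigma^{1/12}. \tag{9}$$

Take a union bound over $t,x,y,r$. Including Step 1, the total failure probability is at most
$$e^{-p}+2(L+1)\sum_{r\ge\lambda n}e^{-\ell(r)}\le n^{-20}.$$
Since $\sigma\ge\lambda$, the terms $1/\log n$ and $\log^{-3}n$ are at most $\sigma^{1/12}$. So (6)–(9) give $|\langle Vx,y\rangle|\le C\sigma^{1/12}$ for all $x,y\in\mathcal N_r$. Now apply (2) in each variable. ∎

Fix such a $V$. From now on $G$ and $V$ are deterministic. They satisfy
$$u_G(\sigma)^4\,u_V(\sigma)^{1920}\le C\sigma\qquad\text{for all }0<\sigma\le1. \tag{10}$$
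Indeed, if $\sigma\le\log^{-8}n$, then (3) gives $u_G(\sigma)\le C\sigma^{1/4}$. Otherwise $\lambda\le\sigma^{1/160}$, and (5) gives $u_V(\sigma)\le C\sigma^{1/1920}$.

## 5. A subgaussian orthogonal matrix

**Proposition 10.** For every $n\ge2$ there is a random product $Q$ of $O(n\log n)$ gates with
$$\kappa_p(Q)\le C\sqrt{p/n}\qquad\text{for all }p\ge1 .$$

*Proof.* Only $p\le n$ needs proof. First let $n$ be a large power of 4.

Let $Q_0$ be the matrix of Lemma 5 formed from four copies of $G$ and 1920 copies of $V$, with fresh signs. Using (10) with $\sigma=(p/n)^{1/3}$ gives $\kappa_p(Q_0)\le C(p/n)^{1/3}$. This bound also holds, trivially, for $p>n$.

Put $Q_1=HDQ_0$ and $\delta=(p/n)^{1/4}$. By Lemma 6, for $|x|\le1$,
$$\|\operatorname{dist}(Q_1x,K)\|_{L^p}\le C(\ell(p)/n)^{1/3}\le C\delta .$$
For a point of $K$, the coordinates of absolute value greater than $1/(\delta\sqrt n)$ have sum of squares at most $\delta^2n\cdot16/n=16\delta^2$. Remove these coordinates from the point of $K$ nearest to $Q_1x$. This gives a decomposition
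$$Q_1x=a+b,\qquad a\in K,\qquad\|a\|_\infty\le\frac1{\delta\sqrt n},\qquad\big\||b|\big\|_{L^p}\le C\delta .$$

Let $Q_1'$ be an independent copy of $Q_1$, and define $Q=(Q_1')^{\mathsf T}\widetilde DQ_1$. This matrix does not depend on $p$. For $|y|\le1$, decompose $Q_1'y=a'+b'$ in the same way. Then
$$\langle Qx,y\rangle=\langle\widetilde D(a+b),a'+b'\rangle .$$
By (F1), the $L^p$ norm of this expression with respect to $\widetilde D$ is at most
$$|b||b'|+\sqrt p\,\big(\|a\|_4\|a'\|_4+\|a\|_\infty|b'|+\|a'\|_\infty|b|\big)\le|b||b'|+4\delta^2+\delta|b'|+\delta|b| .$$
Since $b$ and $b'$ are independent, the full $L^p$ norm is at most $C\delta^2=C\sqrt{p/n}$.

Now let $n$ be arbitrary. For bounded $n$ take $Q=I$. Otherwise let $n'$ be the largest power of 4 not exceeding $n$, and cover the coordinates by four sets $I_1,\dots,I_4$ of size $n'$. Let $Q^{[i]}$ act on $I_i$ as an independent copy of the matrix just constructed, and as the identity elsewhere. Put $Q=Q^{[4]}\cdots Q^{[1]}$.

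Write $x=\sum_ix_i$, with $x_i$ supported on $I_i\setminus\bigcup_{j<i}I_j$. Then $Qx_i=Q^{[4]}\cdots Q^{[i]}x_i$. Conditioning on the factors with index greater than $i$ gives $\|\langle Qx_i,y\rangle\|_{L^p}\le C\sqrt{p/n'}$. Sum over $i$. ∎

## 6. From subgaussian to uniform

Partition the coordinates into blocks $J$ whose sizes lie between $\lceil\log n\rceil$ and $2\lceil\log n\rceil$. Let $R$ apply independent Haar orthogonal matrices to the blocks.

Let $\mathcal K$ be Kac's walk with $N=\lceil4n\log n\rceil$ steps. Each step chooses a uniform pair of distinct coordinates and rotates their plane by a uniform angle. With $Q$ from Proposition 10, and with all three factors independent, define
$$U=\mathcal KRQ .$$
This is a product of $O(n\log n)$ gates.

In this section, products, squares and square roots of vectors are taken coordinatewise.

### 6.1 Heavy blocks

Fix a unit vector $x$ and put $X=\sqrt n\,Qx$, so that $|X|^2=n$. Call a block $J$ *heavy* if $|X_J|^2>\Lambda|J|$. Let $Y=\sum_{J\text{ heavy}}|X_J|^2$.

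**Lemma 11.** There are absolute constants $\Lambda\ge2$ and $c_0>0$ such that $\mathbb Ee^{c_0Y/2}\le e$.

*Proof.* Proposition 10 and the Taylor series of $\cosh$ give $\mathbb E\cosh\langle X,y\rangle\le e^{C|y|^2}$ for all $y$. For a set $S$ of coordinates, substitute $y=\sqrt{2c_0}\,g_S$ with $g$ standard Gaussian, and average over $g$. For a small enough $c_0\le1$,
$$\mathbb Ee^{c_0|X_S|^2}\le(1-4Cc_0)^{-|S|/2}\le e^{|S|}.$$

Let $\Lambda=4/c_0$. If $S$ is the union of the heavy blocks, then $c_0Y/2\le c_0|X_S|^2-2|S|$. Summing over all unions $S$ of blocks,
$$\mathbb Ee^{c_0Y/2}\le\sum_Se^{-|S|}=\prod_J\big(1+e^{-|J|}\big)\le(1+1/n)^n\le e.\qquad∎$$

### 6.2 Kac's walk from a bounded profile

We use a form of the proportional coupling of Pillai and Smith [PS]. At step $t$, choose a uniform pair $(i,j)$ of distinct coordinates and a uniform angle $\varphi$. Let $\Psi_t$ be the map that replaces $(z_i,z_j)$ by
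$$\sqrt{z_i^2+z_j^2}\,(\cos\varphi,\sin\varphi).$$
Put $\Psi=\Psi_N\circ\cdots\circ\Psi_1$. The following properties follow directly from the form of a single step.

1. For each fixed $z$, $\Psi(z)$ has the law of $\mathcal Kz$.
2. $\Psi$ is 1-Lipschitz and preserves norms.
3. $\Psi(z)^2=\Pi z^2$ for a nonnegative random matrix $\Pi$ that does not depend on $z$.
4. If $zz'\ge0$ coordinatewise, then $\Psi(z)\Psi(z')\ge0$ coordinatewise.

Let $g$ be a standard Gaussian vector independent of $\Psi$. Define $\zeta$ blockwise by $\zeta_J=\sqrt{|J|}\,g_J/|g_J|$.

**Lemma 12.** There is an absolute constant $c_1>0$ such that, for every $0<\alpha\le c_1$ and every $v\in[0,\Lambda]^n$ with coordinate average $\bar v$,
$$\mathbb E\exp\big(\alpha|\Psi(\sqrt v\,\zeta)-\Psi(\zeta)|^2\big)\le C\exp\big(4\alpha n(\bar v-1)^2\big).$$

*Proof.* *Step 1: replace $\zeta$ by $g$.* The function $\mathcal H(a,b)=\sum_i(\sqrt{a_i}-\sqrt{b_i})^2$ is jointly convex on pairs of nonnegative vectors. By properties 3 and 4, for every $z$,
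$$|\Psi(\sqrt v\,z)-\Psi(z)|^2=\mathcal H\big(\Pi(vz^2),\Pi z^2\big).$$
This is a convex function of $z^2$. Since $\mathbb E[g^2\mid\zeta]=\zeta^2$, Jensen's inequality shows that it suffices to prove the lemma with $g$ in place of $\zeta$.

*Step 2: a Markov chain of variances.* This step uses the idea of hidden temperatures from the Kipnis–Marchioro–Presutti model [DFG]. Put $g^0=g$, $v^0=v$ and $g^t=\Psi_t(g^{t-1})$. If step $t$ uses the pair $(i,j)$, let
$$\beta_t=\frac{(g_i^{t-1})^2}{(g_i^{t-1})^2+(g_j^{t-1})^2},\qquad v_i^t=v_j^t=\beta_tv_i^{t-1}+(1-\beta_t)v_j^{t-1},$$
and leave the other coordinates of $v^{t-1}$ unchanged. By induction, $v^t\in[0,\Lambda]^n$ and
$$\Psi_t\circ\cdots\circ\Psi_1(\sqrt v\,g)=\sqrt{v^t}\,g^t .$$

Let $\mathcal F_t$ be generated by the first $t$ pairs and by $\beta_1,\dots,\beta_t$. It determines $v^t$. We claim that $g^t$ is standard Gaussian and independent of $\mathcal F_t$.

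Assume this at time $t-1$, and condition on $\mathcal F_{t-1}$ and on the next pair. The variable $\beta_t$ depends only on the direction of $(g_i^{t-1},g_j^{t-1})$. That direction is uniform, and is independent of the radius and of the other coordinates. The step replaces it by a fresh uniform direction. This proves the claim. It also shows that, given $\mathcal F_{t-1}$ and the pair, $\beta_t$ is the squared cosine of a uniform angle.

We have $(\sqrt a-1)^2\le(a-1)^2$ for $a\ge0$, and $\mathbb Ee^{ag_1^2}\le e^{2a}$ for $0\le a\le1/4$. So for $\alpha\le1/(4\Lambda^2)$, conditioning on $\mathcal F_N$ gives
$$\mathbb E\exp\big(\alpha|\Psi(\sqrt v\,g)-\Psi(g)|^2\big)\le\mathbb E\exp\Big(2\alpha\sum_i(v_i^N-1)^2\Big). \tag{11}$$

Let $\bar v^t$ be the coordinate average of $v^t$. Put $\Gamma_t=\sum_i(v_i^t-\bar v^t)^2$ and $\Delta=n(\bar v^N-\bar v)$. Then
$$\sum_i(v_i^N-1)^2\le\Gamma_N+2\Delta^2/n+2n(\bar v-1)^2. \tag{12}$$

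*Step 3: $\Gamma_N$ has a bounded exponential moment.* Condition on $\mathcal F_{t-1}$, and write
$$d=v_i^{t-1}-v_j^{t-1},\qquad q=\tfrac12(v_i^{t-1}+v_j^{t-1})-\bar v^{t-1},\qquad\gamma=\beta_t-\tfrac12 .$$
Given the pair, $|\gamma|\le\frac12$, $\mathbb E\gamma=0$ and $\mathbb E\gamma^2=\frac18$.

The sum of squares about the new average is at most the sum of squares about the old one. Hence
$$\Gamma_t-\Gamma_{t-1}\le\xi:=2(q+\gamma d)^2-\big(2q^2+\tfrac12d^2\big)=-\tfrac12d^2+4q\gamma d+2\gamma^2d^2 .$$
We have $\mathbb E\xi=-\frac14\mathbb Ed^2$, $|\xi|\le3\Lambda|d|\le3\Lambda^2$, and $\mathbb Ed^2=2\Gamma_{t-1}/(n-1)$.

Let $0<a\le a_0:=1/(72\Lambda^2)$. Using $e^z\le1+z+z^2$ for $|z|\le1$,
$$\mathbb Ee^{a\xi}\le1-\Big(\frac a4-9a^2\Lambda^2\Big)\mathbb Ed^2\le\exp\Big(-\frac{a\Gamma_{t-1}}{4n}\Big).$$
Thus $\mathbb E[e^{a\Gamma_t}\mid\mathcal F_{t-1}]\le\exp\big(a(1-\frac1{4n})\Gamma_{t-1}\big)$ for all such $a$. Iterating, and using $\Gamma_0\le\Lambda^2n$,
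$$\mathbb Ee^{a_0\Gamma_N}\le\exp\big(a_0e^{-N/(4n)}\Lambda^2n\big)\le2. \tag{13}$$

*Step 4: $\Delta$ is subgaussian.* Since $\Psi$ preserves norms, $\sum_iv_i^N(g_i^N)^2=\sum_iv_ig_i^2$. Taking conditional expectations given $\mathcal F_N$ yields
$$\Delta=\mathbb E\Big[\sum_iv_i(g_i^2-1)\,\Big|\,\mathcal F_N\Big].$$
Recall that $\mathbb Ee^{a(g_1^2-1)}\le e^{2a^2}$ for $|a|\le1/4$. By Jensen's inequality, $\mathbb Ee^{a\Delta}\le e^{2a^2\Lambda^2n}$ for $|a|\le1/(4\Lambda)$. Chernoff's bound gives
$$\mathbb P(|\Delta|>z)\le2e^{-z^2/(8\Lambda^2n)} \tag{14}$$
for $0<z\le\Lambda n$. Since $|\Delta|\le\Lambda n$, this holds for all $z>0$.

By (13), (14) and Cauchy–Schwarz, $\mathbb E\exp(2\alpha\Gamma_N+4\alpha\Delta^2/n)\le C$ once $c_1$ is small enough. Combine this with (11) and (12). ∎

### 6.3 Proof of Theorem 1

Take $Q$, $g$ and $\Psi$ independent. For a unit vector $x$ put $X=\sqrt n\,Qx$, and define
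$$\widehat X_J=\frac{|X_J|}{\sqrt{|J|}}\,\zeta_J,\qquad\Theta(x)=n^{-1/2}\,\Psi(\widehat X).$$
Given $Q$, the vector $\widehat X$ has the law of $RX$. By property 1, $\Theta(x)$ has the law of $Ux$.

Let $v_i=0$ on heavy blocks, and $v_i=|X_J|^2/|J|$ for $i$ in any other block $J$. Then $v\in[0,\Lambda]^n$, and
$$|\widehat X-\sqrt v\,\zeta|^2=Y,\qquad n(\bar v-1)^2=Y^2/n\le Y .$$
Since $\Psi$ is 1-Lipschitz,
$$|\sqrt n\,\Theta(x)-\Psi(\zeta)|^2\le2Y+2|\Psi(\sqrt v\,\zeta)-\Psi(\zeta)|^2 .$$
Let $\alpha=\min(c_1,c_0/10)$. Apply Lemma 12 conditionally on $Q$, and then Lemma 11:
$$\mathbb E\exp\Big(\frac\alpha2|\sqrt n\,\Theta(x)-\Psi(\zeta)|^2\Big)\le C\,\mathbb Ee^{5\alpha Y}\le C .$$

The vector $\Psi(\zeta)$ does not depend on $x$. So the triangle inequality and Cauchy–Schwarz bound an exponential moment of $n|\Theta(x)-\Theta(x')|^2$ by a constant. After decreasing the exponent, Jensen's inequality gives
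$$\mathbb E\exp\big(cn|\Theta(x)-\Theta(x')|^2\big)\le2\qquad\text{for all }x,x'\in S^{n-1}. \tag{15}$$

(a) Let $x'$ be uniform and independent of everything else. Then $\Theta(x')$ has the law of $Ux'$, which is $\mu$. So (15) gives the coupling. Inequality (1) follows from the coupling and (F3), after decreasing $c$.

(b) Run two chains, one from $x$ and one from a uniform point. While they are more than $t$ apart, apply a fresh copy of $\Theta$ to both. Once they are within distance $t$, apply the same fresh copy of $U$ to both, which preserves their distance.

Each chain separately has the transitions $y\mapsto Uy$. After $j$ steps, the first has the law of $U^{(j)}x$ and the second is uniform. By (15) and Markov's inequality, they are still more than $t$ apart with probability at most $(2e^{-cnt^2})^j$. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** We use chaining in two regimes, as in Klartag and Mendelson [KM].

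Let $P$ be the projection onto the first $m$ coordinates. The function $f(y)=\sqrt{n/m}\,|Py|$ is $\sqrt{n/m}$-Lipschitz, and $\mathbb Ef(\theta)^2=1$. By (F3), $|\mathbb Ef(\theta)-1|\le C/\sqrt m$. So (1) gives $\big\||\Phi x|-1\big\|_{L^p}\le C\sqrt{p/m}$ for every unit vector $x$ and every $p\ge1$.

Put $\Xi=\Phi^{\mathsf T}\Phi-I$. The last bound, together with polarization, gives
$$\|\langle\Xi x,y\rangle\|_{L^p}\le C\sqrt{p/m}\,|x||y|\quad(p\le m),\qquad\big\||\Phi x|\big\|_{L^p}\le C\sqrt{p/m}\,|x|\quad(p\ge m). \tag{16}$$

By approximation we may assume that $T$ is finite. Talagrand's majorizing measure theorem [Ta14] provides maps $\pi_j:T\to T$, each with at most $2^{2^j}$ values and equal to the identity for large $j$, such that
$$\sup_{x\in T}\sum_{j\ge1}2^{j/2}|d_j(x)|\le Cw(T),\qquad d_j(x)=\pi_jx-\pi_{j-1}x .$$

Let $j_0$ be the least integer with $2^{j_0}\ge\log(2/\delta)$, and let $j_1=\lfloor\log_2m\rfloor\ge j_0$. Consider the inequalities
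$$\begin{aligned}
|\langle\Xi\pi_{j_0}x,\pi_{j_0}x\rangle|&\le C\,2^{j_0/2}/\sqrt m,\\
|\langle\Xi d_j(x),\pi_jx+\pi_{j-1}x\rangle|&\le C\,2^{j/2}|d_j(x)|/\sqrt m&&(j_0<j\le j_1),\\
|\Phi d_j(x)|&\le C\,2^{j/2}|d_j(x)|/\sqrt m&&(j>j_1).
\end{aligned}$$
At level $j$ there are at most $4^{2^j}$ distinct inequalities. By (16) with $p=2^j$ and Markov's inequality, each fails with probability at most $e^{-3\cdot2^j}$. So all of them hold except with probability $\sum_{j\ge j_0}e^{-2^j}\le\delta$.

On that event, the first two lines bound $|\Phi\pi_{j_1}x|^2-1$ by telescoping. Hence, for all $x\in T$,
$$\big||\Phi x|-1\big|\le\big||\Phi\pi_{j_1}x|^2-1\big|+\sum_{j>j_1}|\Phi d_j(x)|\le C\,\frac{2^{j_0/2}+w(T)}{\sqrt m}\le\varepsilon.\qquad∎$$

**Proof of Corollary 3.** This is Milman's net argument [Mil]. Put $\eta=\varepsilon/8$, and take an $\eta$-net of the unit sphere of $E$ with at most $(3/\eta)^{\dim E}$ points. By (1), each net point satisfies $\big|\|Ux\|_*-M\big|\le\eta M$, except with probability $4e^{-c\eta^2k_*}$. By the assumption on $\dim E$, all net points satisfy this with the stated probability.

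On this event, the maximum $S$ of $\|Ux\|_*$ over the unit sphere of $E$ satisfies $S\le(1+\eta)M+\eta S$. The minimum is at least $(1-\eta)M-\eta S$. These give the two bounds.

For the $\ell_1$ norm, $b=\sqrt n$ and $M\ge\sqrt{2n/\pi}$, so $k_*\ge2n/\pi$. ∎

**Proof of Corollary 4.** We combine Theorem 1(b) with a volume-ratio argument in the manner of Szarek [Sza]. Comparing the volume of a cone with that of the $\ell_1$ ball containing it,
$$\mu\{y:\|y\|_1\le a\sqrt n\}\le\frac{\operatorname{vol}(a\sqrt nB_1^n)}{\operatorname{vol}(B_2^n)}\le\frac{(2a\sqrt n)^n/n!}{(2/\sqrt n)^n}\le(ea)^n .$$

Put $\eta=(30e)^{-1/\alpha}$. We may assume that $n$ is large in terms of $\alpha$, since otherwise $\|y\|_1\ge|y|$ suffices. Then there is $j=j(\alpha)$ with $(2e^{-cn\eta^2})^j\le\eta^n$. By Theorem 1(b) with $t=\eta$, every unit vector $x$ satisfies
$$\mathbb P\big(\|U^{(j)}x\|_1\le2\eta\sqrt n\big)\le(3e\eta)^n+\eta^n\le(10\eta)^n .$$

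Take a union bound over an $\eta$-net of the unit sphere of $E$. The failure probability is at most
$$(3/\eta)^{(1-\alpha)n}(10\eta)^n\le(30\eta^\alpha)^n=e^{-n}.$$
Since $\|\cdot\|_1\le\sqrt n\,|\cdot|$, on the complementary event $\|U^{(j)}x\|_1\ge\eta\sqrt n$ for every unit vector $x\in E$. For the splitting, apply this with $\alpha=1/2$ to both coordinate halves. ∎

## 8. The number of gates is optimal

**Proposition 13.** Suppose that a random product $U$ of at most $N$ gates has the coupling property of Theorem 1(a), for a fixed $c>0$. Then $N\ge\frac n{32}\log_2\frac n{16}$ for all sufficiently large $n$.

*Proof.* We use Ailon's matrix entropy [Ail],
$$\mathcal E(W)=-\sum_{i,j}W_{ij}^2\log_2W_{ij}^2 .$$
A gate acting on rows $a,b$ preserves each $q_j=W_{aj}^2+W_{bj}^2$. The contribution of these two entries to $\mathcal E$ lies between $-q_j\log_2q_j$ and $-q_j\log_2q_j+q_j$. Since $\sum_jq_j=2$, a gate changes $\mathcal E$ by at most 2. As $\mathcal E(I)=0$, we get $\mathcal E(U)\le2N$.

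Let $y$ be a column of $U$. The coupling gives $\mathbb E\|y\|_1\ge\sqrt{2n/\pi}-O(1)\ge\sqrt n/2$. Let $y'$ keep the entries of $y$ of absolute value at most $4/\sqrt n$. Then $\|y\|_1\le\sqrt n/4+\sqrt n\,|y'|$, so $\mathbb E|y'|^2\ge1/16$. Each column therefore contributes at least $\frac1{16}\log_2\frac n{16}$ to $\mathbb E\,\mathcal E(U)$. ∎

This lower bound concerns products of orthogonal gates. We make no claim about general arithmetic circuits.
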